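\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{invariant}{Invariant}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{definition}
\newtheorem{algo}{Algorithm}

\newcommand{\eps}{\varepsilon}
\newcommand{\ceil}[1]{\left\lceil #1\right\rceil}
\newcommand{\Thin}{\mathrm{Thin}}
\newcommand{\sep}{\mathrm{sep}}

\title{Optimal Quantile Summaries for Weighted Streams and Arbitrary Merges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A quantile summary reads $n$ elements of an ordered universe and can then report any quantile up to an error $\eps$. For unit weights, the Greenwald-Khanna (GK) summary does this in $O(\frac1\eps\log(\eps n))$ space, which is optimal for deterministic comparison-based algorithms. Assadi, Joshi, Prabhu, and Shah [ICDT'23] extended it to weighted elements. Their bounds, and the later improvement of their update time, grow with the weights.

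\medskip
We give a deterministic summary for arbitrary positive real weights with $O(\frac1\eps\log(\eps n))$ space and $O(\log\frac1\eps)$ worst-case time per update and per query. It needs no advance knowledge of the stream. Both the space and the update time are optimal.

\medskip
We also determine the space needed when summaries can be merged in any order. Given a bound $N$ on the number of elements, $O(\frac1\eps\log(\eps N))$ space suffices, down from $O(\frac1\eps\log^2(\eps N))$. Without such a bound the GK guarantee is impossible, and we characterize the achievable space bounds up to constant factors. As a consequence we obtain a fully mergeable randomized summary of size $O(\frac1\eps\log\log\frac1\delta)$ with failure probability $\delta$.
\end{abstract}

\section{Introduction}

Let $S$ be a collection of $n$ elements from a totally ordered universe. Each element $x$ has a positive real weight $w(x)$, and the weights sum to $W$. Write $w(<y)$ and $w(\le y)$ for the weight of the elements that are smaller than $y$ and at most $y$, respectively. A $\phi$-quantile of $S$ is an element $x$ with $w(<x)<\phi W\le w(\le x)$. We study small data structures that find quantiles approximately and that access elements only by comparing them.

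\begin{definition}[\textbf{Weighted Quantile Summary}]\label{def:summary}
An \emph{$\eps$-approximate quantile summary} of $S$ is a data structure that, given any $\phi\in(0,1]$, returns an element $x$ of $S$ with
\[
w(\le x)\ge(\phi-\eps)W\qquad\text{and}\qquad w(<x)<(\phi+\eps)W .
\]
\end{definition}

In the streaming model the elements arrive one at a time and the summary is updated after each. For unit weights, Manku, Rajagopalan, and Lindsay~\cite{MRL98} achieved $O(\frac1\eps\log^2(\eps n))$ space. Greenwald and Khanna~\cite{GK01} reduced this to $O(\frac1\eps\log(\eps n))$, and Cormode and Vesel\'y~\cite{CV20} proved a matching lower bound for deterministic comparison-based summaries.

For positive integer weights, Assadi, Joshi, Prabhu, and Shah~\cite{AJPS23} gave a summary with $O(\frac1\eps\log(\eps W))$ space and update time
\[
O\Big(\log\tfrac1\eps+\log\log(\eps W)+\tfrac{\log^2(\eps W)}{\eps n}\Big).
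\]
This matches the unweighted bounds when the weights are polynomial in $n$ and $\eps\ge n^{-1+\Omega(1)}$. Gribelyuk, Sawettamalya, Wu, and Yu~\cite{GSWY24} then simplified the GK summary. They also lowered the weighted update time to $O(\log\frac1\eps+\log\log(\eps W/w_{\min}))$, where $w_{\min}$ is the smallest weight. Large ratios between weights arise naturally. Under exponential time decay, for example, $\log(W/w_{\min})$ is linear in $n$, and the space bound above is no better than storing the stream. The first question we address is whether weights need to cost anything at all.

A weighted update is a merge with a summary of one element. Our second question concerns general merges.

\begin{definition}[\textbf{Full Mergeability}~\cite{ACH13}]
A summary is \emph{fully mergeable} if it has an operation that turns summaries of $S_1$ and $S_2$ into a summary of their multiset union, such that the error and space guarantees hold after any binary tree of merges that starts from single elements.
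\end{definition}

Agarwal et al.~\cite{ACH13} showed that the GK summary supports a restricted, one-way form of merging and conjectured that it is not fully mergeable. The best previous deterministic comparison-based bound with full mergeability is $O(\frac1\eps\log^2(\eps N))$ for inputs of at most $N$ elements~\cite{MRL98}; see~\cite{DV26} for a recent account. Can the GK bound be achieved under arbitrary merges?

\subsection{Our Contributions}

We answer both questions. For streams with arbitrary positive weights, Section~\ref{sec:stream} gives a deterministic summary with $O(\frac1\eps\log(\eps n))$ space and $O(\log\frac1\eps)$ worst-case update and query time (Theorem~\ref{thm:stream}). There is no assumption relating $\eps$, $n$ and $W$, and neither $n$ nor $W$ is known in advance. The space is optimal by~\cite{CV20}, and the update time is optimal by a counting argument (Theorem~\ref{thm:time}). Even for unit weights, this removes the $\log\log(\eps n)$ term from the update times of~\cite{AJPS23,GSWY24}.

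For merges, suppose that a summary of about $2^j$ elements may store $k_j$ of them. We show that the best deterministic error is governed by $\sum_j 1/k_j$, summed over the sizes at which the input no longer fits (Theorems~\ref{thm:merge} and~\ref{thm:lower}). This has two consequences, both valid for arbitrary weights.
\begin{itemize}
\item If a bound $N$ on the number of elements is known, the optimal space $O(\frac1\eps\log(\eps N))$ is achievable with full mergeability.
\item If no bound is known, space $O(\frac1\eps\log(\eps n)(\log\log(\eps n))^{1+\gamma})$ is achievable for every fixed $\gamma>0$ and impossible for $\gamma=0$. In particular, no merge procedure preserves the GK guarantee for all $n$, which proves the conjecture of Agarwal et al.\ in this form.
\end{itemize}
Section~\ref{sec:random} applies the first of these to randomized summaries. Karnin, Lang, and Liberty~\cite{KLL16} achieved $O(\frac1\eps\log\log\frac1\delta)$ space for streams, which is optimal for small enough $\delta$, but needed $O(\frac1\eps(\log\log\frac1\delta)^2)$ for merges. We close this gap, again for arbitrary weights (Theorem~\ref{thm:random}).

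All our upper bounds use the greedy summary of Section~\ref{sec:greedy}. It keeps $k$ elements and, when it overflows, combines the cheapest adjacent pair. Two of its ingredients follow~\cite{GSWY24}: the older of two neighbors absorbs the younger one on either side, and the analysis charges each element the inverse of its age. Removing a cheapest element also appears in the GKAdaptive heuristic~\cite{GK01,LWYC16}. The new step is to measure age by the error incurred so far, instead of by the number or weight of later elements. Integrating over this clock bounds the error by an entropy (Theorem~\ref{thm:greedy}). That bound is insensitive to the range of the weights, and it telescopes along a merge tree.

\subsection{Further Related Work}

Ivkin et al.~\cite{ILL19} gave randomized summaries for weighted streams with $O(\log\frac1\eps)$ update time. Outside the comparison model, the q-digest~\cite{SBAS04} is deterministic and fully mergeable in $O(\frac1\eps\log|U|)$ space over a known universe $U$, and Gupta, Singhal, and Wu~\cite{GSW24} achieve $O(\frac1\eps)$ words on streams of integers. Our lower bounds do not apply to that model. For mergeable summaries with relative error, see~\cite{CKLTV23,DV26}.

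\section{Basic Setup}\label{sec:setup}

We assume $\eps\le1/8$. Logarithms are in base two, and inside $O(\cdot)$ they are taken to be at least one. A memory word holds an element, a counter, or a weight. Comparisons, arithmetic on weights, and standard word operations take unit time.

A \emph{prefix} is a downward closed subset of the universe. For a weighted multiset $A$, let $A(I)$ be its weight inside the prefix $I$, and define
\[
\|A-B\|:=\max_I|A(I)-B(I)| .
\]
This distance satisfies the triangle inequality, and $\|(A\cup A')-(B\cup B')\|\le\|A-B\|+\|A'-B'\|$. All unions are multiset unions.

Each of our summaries represents $S$ by a weighted multiset $\hat S$ of input elements with total weight $W$. It answers the query $\phi$ with the exact $\phi$-quantile of $\hat S$. We call $\|S-\hat S\|$ its \emph{error}.

\begin{claim}\label{clm:query}
There are two prefixes, depending only on $S$, $\phi$ and $\eps$, such that the answer is correct whenever $|S(I)-\hat S(I)|\le\eps W$ for both. In particular, a summary with error at most $\eps W$ is $\eps$-approximate.
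\end{claim}
\begin{proof}
Let $I_1=\{y:w(\le y)<(\phi-\eps)W\}$ and $I_2=\{y:w(<y)<(\phi+\eps)W\}$. The answer $x$ is correct if $x\in I_2\setminus I_1$. If $x\in I_1$, then $\hat S(I_1)\ge\phi W$ and $S(I_1)<(\phi-\eps)W$. If $x\notin I_2$, then $\hat S(I_2)<\phi W$ and $S(I_2)\ge(\phi+\eps)W$.
\end{proof}

We also need a standard offline operation. For $A$ of total weight $M$ and an integer $m\ge1$, the multiset $\Thin(A,m)$ is computed as follows. Scan $A$ in sorted order and close a group whenever the weight of the current group reaches $M/m$ or $A$ ends. Replace each group by its last element, carrying the weight of the group. There are at most $m$ groups. A prefix splits at most one of them, and the part it contains weighs less than $M/m$. Hence
\begin{equation}\label{eq:thin}
|\Thin(A,m)|\le m\qquad\text{and}\qquad\|A-\Thin(A,m)\|\le M/m .
\end{equation}

\section{A Greedy Summary of Fixed Capacity}\label{sec:greedy}

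The greedy summary has one parameter, its \emph{capacity} $k\ge1$. It keeps a sorted list of input elements, called \emph{entries}, with ties broken by arrival order. An entry $e$ stores its arrival number, a \emph{mass} $G(e)$, and two \emph{loads} $L(e)$ and $R(e)$. The multiset $\hat S$ consists of the entries weighted by their masses.

Two adjacent entries $a<b$ can be \emph{folded}, which means that the older one absorbs the younger:
\begin{itemize}
\item If $b$ is older, add $G(a)$ to both $G(b)$ and $L(b)$, and delete $a$.
\item If $a$ is older, add $G(b)$ to both $G(a)$ and $R(a)$, and delete $b$.
\end{itemize}
The \emph{cost} of the pair is the value that the updated load would take, namely $L(b)+G(a)$ in the first case and $R(a)+G(b)$ in the second.

\begin{algo}\label{alg:greedy}
The greedy summary. For each arriving element $x$:
\begin{enumerate}
\item[(i)] Insert $x$ between its neighbors $a<x<b$, with $G(x)=w(x)$, $L(x)=L(b)$ and $R(x)=R(a)$. A missing neighbor supplies the load $0$.
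\item[(ii)] If there are now $k+1$ entries, fold an adjacent pair of minimum cost.
\end{enumerate}
\end{algo}

\begin{theorem}\label{thm:greedy}
Assign to the input elements any numbers $\pi(x)>0$ with $\sum_x\pi(x)\le1$. Then the error of Algorithm~\ref{alg:greedy} is at most
\[
\frac{16}{k}\sum_x w(x)\,\max\Big\{1,\ \log\frac1{k\,\pi(x)}\Big\}.
\]
In particular, it is at most $\frac{16W}{k}\max\{1,\log\frac nk\}$. The algorithm uses $O(k)$ space and $O(\log k)$ worst-case time per element.
\end{theorem}

The numbers $\pi(x)$ appear only in the analysis, and the second bound is the case $\pi(x)=1/n$. For the running time, keep the entries in a balanced search tree and the costs in a heap; an update changes $O(1)$ costs. It remains to bound the error.

Let $\tau$ be the largest cost of a fold performed so far, with $\tau=0$ initially. Loads are created only by folds and by copying, so every load is at most $\tau$. We show first that the error is at most $\tau$ and then that $\tau$ is small.

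\subsection{The Main Invariant}

Every element $x$ seen so far has a \emph{host} $h(x)$ among the entries. On arrival $h(x)=x$, and in a fold the surviving entry takes over the elements hosted by the deleted one. Thus $G(e)$ is the weight hosted by $e$.

\begin{invariant}\label{inv:load}
For every entry $e$, the set $\{x:x<e\le h(x)\}$ has weight at most $L(e)$, and the set $\{x:h(x)\le e<x\}$ has weight at most $R(e)$.
\end{invariant}

\begin{lemma}\label{lem:error}
Algorithm~\ref{alg:greedy} maintains Invariant~\ref{inv:load}, and its error is at most $\tau$.
\end{lemma}
\begin{proof}
Suppose that $z$ is inserted. Since $h(z)=z$, it belongs to none of the sets in the invariant. If $x<z\le h(x)$, then $z$ has a right neighbor $b$ and $x<b\le h(x)$. So $L(z)=L(b)$ is a valid bound, and $R(z)$ is symmetric.

Suppose next that $b$ absorbs its left neighbor $a$; the other case is symmetric. For a remaining entry $e\neq b$, neither of the conditions $e\le h(x)$ and $h(x)\le e$ changes. The condition $h(x)\le b$ does not change either. The condition $b\le h(x)$ becomes true for elements of total weight $G(a)$, and $L(b)$ grows by this amount.

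For a prefix $I$, we have
\[
S(I)-\hat S(I)=w\{x\in I:h(x)\notin I\}-w\{x\notin I:h(x)\in I\}.
\]
If the first set is nonempty, let $b$ be the first entry outside $I$. Its elements satisfy $x<b\le h(x)$, so its weight is at most $L(b)\le\tau$. Symmetrically, the second set has weight at most $\tau$.
\end{proof}

\subsection{The Error Analysis}

Let $\tau_x$ be the value of $\tau$ just before $x$ arrives. An entry $e$ hosts only elements that arrived no earlier than $e$. Its loads start at no more than $\tau_e$, and they grow only when its mass grows by the same amount. Therefore
\begin{equation}\label{eq:age}
h(x)=e\ \Rightarrow\ \tau_x\ge\tau_e,\qquad\text{and}\qquad \max\{L(e),R(e)\}\le\tau_e+G(e).
\end{equation}
From now on $\tau$ denotes its final value.

\begin{lemma}\label{lem:potential}
For every $\sigma\in[0,\tau)$,
\[
\Phi(\sigma):=\sum_{x:\ \tau_x\le\sigma}\frac{w(x)}{\sigma-\tau_x+w(x)}\ \ge\ \frac k4 .
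\]
\end{lemma}
\begin{proof}
Consider the moment just before the first fold of cost greater than $\sigma$. Every element seen so far has $\tau_x\le\sigma$. There are $k$ adjacent pairs, and by the greedy rule each of them costs more than $\sigma$.

Fix one pair. Let $o$ be its older entry and $M$ its combined mass. By~\eqref{eq:age} its cost is at most $\tau_o+M$, so $\sigma-\tau_o<M$. Every $x$ hosted by the pair has $\tau_x\ge\tau_o$ and $w(x)\le M$, so its denominator in $\Phi(\sigma)$ is at most $2M$. These elements weigh $M$ in total, and thus contribute at least $1/2$. Each entry lies in at most two pairs, which gives $2\Phi(\sigma)\ge k/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:greedy}]
Integrating Lemma~\ref{lem:potential} over $[0,\tau)$ gives
\[
\frac{k\tau}4\le\sum_x w(x)\ln\Big(1+\frac{\tau-\tau_x}{w(x)}\Big)\le\sum_x w(x)\ln\Big(1+\frac{\tau}{w(x)}\Big).
\]
Put $d(x)=\max\{1,\log\frac1{k\pi(x)}\}$. Since $2^{d(x)}k\pi(x)\ge1$, we have $1+\frac{\tau}{w(x)}\le2^{d(x)}\big(1+\frac{k\tau\pi(x)}{w(x)}\big)$. The tangent at $z=7$ shows that $\ln(1+z)\le\frac z8+\frac54$. Hence
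\[
\frac{k\tau}4\le\sum_x\Big(w(x)d(x)\ln2+\frac{k\tau\pi(x)}8+\frac54w(x)\Big)\le\frac{k\tau}8+2\sum_x w(x)d(x),
\]
where we used $d(x)\ge1$ and $\ln2+\frac54<2$. So $\tau\le\frac{16}k\sum_xw(x)d(x)$, and Lemma~\ref{lem:error} finishes the proof.
\end{proof}

\section{An $O(\frac1\eps\log(\eps n))$ Size Summary for Weighted Streams}\label{sec:stream}

When $n$ is known, Theorem~\ref{thm:greedy} already gives the optimal space for arbitrary weights. We now remove the knowledge of $n$ and reduce the time to $O(\log\frac1\eps)$. To do so we place greedy summaries of growing capacity along a merge-and-reduce cascade in the style of~\cite{MRL98}. Their lifetimes grow by repeated squaring, a standard device (see, e.g.,~\cite{CKLTV23}).

Let $\ell=2\ceil{2/\eps}$, $m_i=2^i\ell$ and $T_i=2^{2^i}$. The cascade has \emph{stages} $i=0,1,2,\dots$, each created when it is first needed. Stage $i$ owns a greedy summary $C_i$ of capacity $16m_i$ and works in \emph{rounds} $r=1,2,\dots$. In round $r$ it reads a \emph{digest} $D_{i,r}$ and writes a \emph{snapshot} $P_{i,r}$. Both are weighted multisets of at most $m_i$ elements, and we set $P_{i,0}=\emptyset$.

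Cut the stream into chunks of $\ell$ elements. The digest $D_{0,r}$ is chunk $r$, and round $r$ of stage $0$ takes place while chunk $r+1$ arrives. For $q\ge1$, round $q$ of stage $i+1$ takes place during rounds $T_i+8q+1,\dots,T_i+8q+8$ of stage $i$. A round of stage $i$ therefore lasts for $8^i\ell$ arrivals.

\begin{algo}\label{alg:stream}
The work of stage $i$ in round $r$.
\begin{enumerate}
\item[(i)] If $r\le T_i$, insert the elements of $D_{i,r}$ into $C_i$.
\item[(ii)] If $r=T_i+8q$ with $q\ge1$, set $D_{i+1,q}=\Thin(D_{i,r-7}\cup\dots\cup D_{i,r},\,m_{i+1})$.
\item[(iii)] Let $p$ be the number of rounds of stage $i+1$ that ended before this round began. Set
\[
P_{i,r}=\Thin\Big(C_i\ \cup\ P_{i+1,p}\ \cup\bigcup_{T_i+8p<r'\le r}D_{i,r'}\ ,\ m_i\Big).
\]
\end{enumerate}
\end{algo}

Round $p+1$ of stage $i+1$ ends with round $T_i+8p+16$ of stage $i$. So $r\le T_i+8p+16$, and step (iii) reads at most $16$ digests.

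\begin{theorem}\label{thm:stream}
There is a deterministic comparison-based algorithm that, given only $\eps$, maintains an $\eps$-approximate quantile summary of a stream with arbitrary positive weights. After $n$ elements it uses $O(\frac1\eps\log(\eps n))$ space. Each update and each quantile query takes $O(\log\frac1\eps)$ time in the worst case.
\end{theorem}

\subsection{Error and Space Analysis}

\begin{lemma}\label{lem:snapshot}
If $D_{i,1}\cup\dots\cup D_{i,r}$ has total weight $M$, then its distance from $P_{i,r}$ is at most $M\big(\frac1\ell+\frac3{m_i}\big)$.
\end{lemma}
\begin{proof}
We use induction on the time at which the snapshot is written; the case $r=0$ is trivial. Split the digests into three parts: those inserted into $C_i$, of weight $M_1$; those numbered $T_i+1,\dots,T_i+8p$, of weight $M_2$; and the rest, which step (iii) reads directly.

The summary $C_i$ receives at most $m_iT_i$ elements. By Theorem~\ref{thm:greedy}, its error is at most $\frac{16M_1}{16m_i}\cdot2^i=M_1/\ell$. By~\eqref{eq:thin}, the second part is within $M_2/m_{i+1}$ of $D_{i+1,1}\cup\dots\cup D_{i+1,p}$. By induction, this union is within $M_2(\frac1\ell+\frac3{m_{i+1}})$ of $P_{i+1,p}$. The final thinning adds at most $M/m_i$. The total is at most
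\[
\frac{M_1+M_2}{\ell}+\frac{4M_2}{2m_i}+\frac M{m_i}\le M\Big(\frac1\ell+\frac3{m_i}\Big).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:space}
After $n$ arrivals the stages use $O(\frac1\eps\log(\eps n))$ space.
\end{lemma}
\begin{proof}
Stage $i$ needs $C_i$, a constant number of recent digests, and its last two snapshots. This is $O(2^i\ell)$ space. Stage $i+1$ is created only after $\ell T_i$ arrivals, so the last existing stage $i$ has $2^i=O(\log(\eps n))$. The sum over the stages is geometric.
\end{proof}

\subsection{An Efficient Implementation}

\paragraph{Scheduling the stages.} A round of stage $i$ sorts, thins and inserts $O(m_i)$ elements. It takes $O(m_i\log m_i)=O(4^i\ell\log\ell)$ steps. At the $t$-th arrival, let $i$ be the number of trailing zeros of $t$ in binary. If stage $i$ has unfinished work in its current round, run it for $O(\log\ell)$ steps. Since $\ell$ is even, stage $i$ is selected $8^i\ell/2^{i+1}=4^i\ell/2$ times per round. With a large enough constant, every round therefore finishes on time. Whatever a stage reads from another stage was completed before its own round began.

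\paragraph{Answering queries.} For $r\ge0$, let $B_r$ be a balanced search tree with subtree weights that holds $P_{0,r}$ and those elements of chunks $r+1$ and $r+2$ that have arrived. Each arriving element is inserted directly into its (at most two) trees. Stage $0$ inserts $P_{0,r}$ into $B_r$ as part of round $r$, which fits in its budget of $O(\ell\log\ell)$ steps.

While chunk $r+2$ arrives, queries are answered from $B_r$; during chunk $1$ they are answered from $B_0$. Only two trees are needed at a time, and each has at most $3\ell$ nodes. So insertions and quantile searches take $O(\log\ell)$ time. By Lemma~\ref{lem:snapshot}, the tree in use is within $4W/\ell\le\eps W$ of the stream so far. Together with Claim~\ref{clm:query} and Lemma~\ref{lem:space}, this proves Theorem~\ref{thm:stream}.

\section{A Fully Mergeable Summary}\label{sec:merge}

The \emph{level} of a summary of $n$ elements is $\ceil{\log n}$. Fix integers $1\le k_0\le k_1\le\cdots$, where $k_j$ is the number of elements that may be stored at level $j$. Let $j_0\ge1$ be the least index with $k_{j_0}<2^{j_0}$, and define
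\[
f_j:=\sum_{i=j_0}^{j}\frac1{k_i}.
\]
The sum is zero when $j<j_0$, and also when there is no such index.

A summary at level $j$ consists of its count $n$ and a greedy summary of capacity $k_j$. A single element is summarized by inserting it into an empty greedy summary.

\begin{algo}\label{alg:merge}
Merging two summaries. Let $j$ be the level of the union. At most one of the two has level $j$.
\begin{enumerate}
\item[(i)] If one of them has level $j$, continue with its greedy summary. Otherwise start an empty greedy summary of capacity $k_j$.
\item[(ii)] For each of the two that has level less than $j$, insert its entries as new elements, using their masses as weights. Their old loads and arrival numbers are discarded.
\end{enumerate}
\end{algo}

\begin{theorem}\label{thm:merge}
For arbitrary positive weights and any merge tree, a level-$j$ summary produced by Algorithm~\ref{alg:merge} has at most $k_j$ entries and error at most $32f_jW$. A merge that produces it takes $O(k_j\log k_j)$ time.
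\end{theorem}
\begin{proof}
Only the error needs an argument, and we use induction on $j$. For $j<j_0$ no fold takes place, so the summary is exact.

Let $j\ge j_0$, and unroll the merges that continued the current greedy summary. It is the result of one run of Algorithm~\ref{alg:greedy} on the entries of summaries $A_1,\dots,A_r$. These have levels less than $j$, and their inputs partition the input. Say that $A_t$ has level $i_t$, count $n_t$, weight $W_t$ and $s_t$ entries. Put $i'_t=\max\{i_t,j_0-1\}$, so that $i'_t<j$.

Give each entry of $A_t$ the value $\pi=n_t/(s_t2^j)$. These values sum to $n/2^j\le1$. We claim that
\[
\frac1{k_j\pi}=\frac{s_t2^j}{k_jn_t}\le2^{j-i'_t+1}.
\]
If $i'_t=i_t$, this follows from $s_t\le k_j$ and $n_t>2^{i_t-1}$. Otherwise it follows from $s_t\le n_t$ and $k_j\ge k_{j_0-1}\ge2^{j_0-1}$.

Since $j-i'_t+1\le2(j-i'_t)$, Theorem~\ref{thm:greedy} bounds the error of this run by
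\[
32\sum_tW_t\,\frac{j-i'_t}{k_j}\le32\sum_tW_t\,(f_j-f_{i_t}).
\]
The inequality holds because $f_j-f_{i_t}$ is a sum of $j-i'_t$ terms, each at least $1/k_j$. By induction, $A_t$ has error at most $32f_{i_t}W_t$. Adding these errors gives $32f_jW$.
\end{proof}

\begin{corollary}\label{cor:merge}
There are deterministic, fully mergeable, $\eps$-approximate quantile summaries for arbitrary positive weights that use
\begin{enumerate}
\item[(a)] $O(\frac1\eps\log(\eps N))$ space, if the number of elements is at most a given $N\ge1/\eps$;
\item[(b)] $O(\frac1\eps\log(\eps n)(\log\log(\eps n))^{1+\gamma})$ space for any fixed $\gamma>0$, with no bound on the number $n$ of elements.
\end{enumerate}
\end{corollary}
\begin{proof}
In both cases we choose $k_0\ge1/\eps$, so that $j_0>\log\frac1\eps$. For (a), let every $k_j$ equal $\ceil{\frac{32}\eps\log(4\eps N)}$. The sum $f_{\ceil{\log N}}$ has at most $\log(4\eps N)$ terms, so it is at most $\eps/32$. For (b), let $a_j=2+\max\{0,j-\log\frac1\eps\}$ and $k_j=\ceil{\frac C\eps a_j\log^{1+\gamma}a_j}$. The series $\sum_{a\ge2}1/(a\log^{1+\gamma}a)$ converges, so $f_j\le\eps/32$ for all $j$ when $C=C(\gamma)$ is large enough.
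\end{proof}

\section{Lower Bounds}\label{sec:lower}

In this section all weights are one and all elements are distinct. The state of a deterministic comparison-based summary is a list of stored input elements together with auxiliary data of any size. Each operation depends only on the auxiliary data and on comparisons among the elements available to it. Discarded elements cannot be recovered, and a query must return a stored element.

\begin{theorem}\label{thm:lower}
Let $1/\eps\le k_0\le k_1\le\cdots$, and define $f_j$ as in Section~\ref{sec:merge}. Suppose that a deterministic comparison-based fully mergeable summary is $\eps$-approximate on inputs of up to $2^J$ elements and stores at most $k_j$ elements at each level $j\le J$. Then $f_J\le81\eps$.
\end{theorem}

Thus $f_J\le\eps/32$ is sufficient and $f_J\le81\eps$ is necessary. If $k_j=O(j\log j)$ for a fixed $\eps$, then $f_J$ tends to infinity. So Corollary~\ref{cor:merge}(b) fails for $\gamma=0$, and no fully mergeable summary has the GK guarantee for all $n$.

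\begin{theorem}\label{thm:time}
Suppose that a deterministic comparison-based $\eps$-approximate summary stores at most $s$ elements after $n\ge1/\eps$ updates. Then on some stream these updates make at least $n\log\frac1{9\eps}-s\ceil{\log s}$ comparisons.
\end{theorem}

For small $\eps$ and $s\log s=o(n)$, this is $\Omega(\log\frac1\eps)$ per update, even amortized.

\subsection{Gaps Between Stored Elements}

Fix a way of building a summary from $n$ input positions. Call a partial order $\preceq$ on the positions \emph{decisive} if two conditions hold. First, all inputs whose order extends $\preceq$ lead to the same auxiliary data and the same list of stored positions. Second, these positions form a chain $e_1\prec\dots\prec e_s$. For a decisive order, let
\[
p_i=|\{x:x\preceq e_i\}|,\qquad q_i=|\{y:e_i\preceq y\}|,\qquad p_0=q_{s+1}=0 .
\]
The following is a version of the gap argument of~\cite{HT10,CV20}.

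\begin{lemma}\label{lem:gap}
If the summary is $\eps$-approximate, then $u_i:=n-p_i-q_{i+1}\le2\eps n$ for $0\le i\le s$.
\end{lemma}
\begin{proof}
Some linear extension lists first the $p_i$ positions $x\preceq e_i$, then $u_i$ other positions, and last the $q_{i+1}$ positions $y\succeq e_{i+1}$. No position in the middle block is stored. If $u_i>2\eps n$, then no stored element is a correct answer for $\phi=(p_i+u_i/2)/n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:time}]
After the updates, sort the stored elements with at most $s\ceil{\log s}$ further comparisons. The comparisons leading to any leaf of the resulting decision tree generate a decisive order. Build a linear extension of this order from smallest to largest. If exactly $i$ stored positions have been listed, then the next position is either $e_{i+1}$ or one of the $u_i$ positions of Lemma~\ref{lem:gap}. So a leaf is reached by at most $(2\eps n+1)^n\le(3\eps n)^n$ input orders. There are thus at least $n!/(3\eps n)^n\ge(9\eps)^{-n}$ leaves, and one of them has depth at least $n\log\frac1{9\eps}$.
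\end{proof}

\subsection{The Lower Bound for Merges}

Call an ordered pair $(x,y)$ \emph{separated} if $x\preceq e\preceq y$ for some stored $e$; we allow $x=y$. Grouping $x$ by the first stored position at or above it, the number of separated pairs is
\[
\sep=\sum_{i=1}^s(p_i-p_{i-1})\,q_i .
\]
This is the area under the staircase of height $q_i$ over $(p_{i-1},p_i]$. By Lemma~\ref{lem:gap}, every corner $(p_i,q_{i+1})$ lies on or above the line $z\mapsto(1-2\eps)n-z$. Also, every separated pair is comparable. Hence
\begin{equation}\label{eq:sep}
\tfrac12(1-2\eps)^2n^2\le\sep\le\tfrac12n(n+1).
\end{equation}
We show that merging two copies of a summary can be made to lower $\sep/n^2$.

\begin{lemma}\label{lem:double}
Consider a decisive order for a merge tree on $n$ positions, whose summary is $\eps$-approximate and stores $s$ elements. Join two copies of this tree by one more merge. The new tree has a decisive order with at most $4\sep-n^2/(8s)$ separated pairs.
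\end{lemma}
\begin{proof}
Let $\psi$ be the largest convex function on $[0,p_s]$ that lies on or below all corners $(p_i,q_{i+1})$, $0\le i\le s$. Its graph is a polygon through the corners with some indices $0=c_0<c_1<\dots<c_m=s$.

\begin{claim}\label{clm:area}
$\int_0^{p_s}\psi\le\sep-n^2/(16s)$.
\end{claim}
\begin{proof}
The function $\psi$ is nonincreasing and $\psi(p_s)=0$. Lemma~\ref{lem:gap} and $\eps\le1/8$ give $\psi(z)\ge3n/4-z$. Thus $3n/4\le p_s\le n$ and $\psi(n/2)\ge n/4$. By convexity, the slope of $\psi$ is at most $-1/2$ throughout $[0,n/2]$.

For $z\in(p_{i-1},p_i]$ we have $q_i-\psi(z)\ge\psi(p_{i-1})-\psi(z)$. The right side is nonnegative, and it is at least $(z-p_{i-1})/2$ if $z\le n/2$. Let $g_i$ be the length of $(p_{i-1},p_i]\cap[0,n/2]$. These lengths sum to $n/2$, so
\[
\sep-\int_0^{p_s}\psi\ge\sum_{i=1}^s\frac{g_i^2}4\ge\frac{n^2}{16s}.\qedhere
\]
\end{proof}

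Call the two copies $A$ and $B$. In each, let \emph{piece} $r$ consist of the stored positions $e_i$ with $c_{r-1}<i\le c_r$. Arrange all stored positions in one list: piece $1$ of $A$, piece $1$ of $B$, piece $2$ of $A$, piece $2$ of $B$, and so on. Keep the old order within each copy. For $x$ and $y$ in different copies, declare $x\prec y$ if $x\preceq e$ and $e'\preceq y$ for stored positions $e,e'$ of their respective copies such that $e$ precedes $e'$ in the list.

This is a partial order. Indeed, suppose that $x\prec y\prec z$, where $x$ and $z$ lie in one copy and $y$ in the other. Following the witnesses along the list gives stored positions $e\prec e'$ in the copy of $x$ with $x\preceq e\prec e'\preceq z$. So $x\prec z$ held already, and the other cases of transitivity are immediate. The order is decisive, since it fixes both child states and every comparison available to the last merge.

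The last merge stores a subset of the list. By the previous paragraph, a pair within one copy that is separated now was separated in that copy before. There are at most $2\sep$ such pairs.

A separated pair across the copies must be comparable. In each copy, $p_{c_r}-p_{c_{r-1}}$ positions $x$ have their first stored position at or above them in piece $r$. If such an $x$ is in $A$, it lies below exactly $q_{c_{r-1}+1}=\psi(p_{c_{r-1}})$ positions of $B$. If it is in $B$, it lies below exactly $q_{c_r+1}=\psi(p_{c_r})$ positions of $A$. The number of comparable pairs across the copies is therefore
\[
\sum_{r=1}^m(p_{c_r}-p_{c_{r-1}})\big(\psi(p_{c_{r-1}})+\psi(p_{c_r})\big)=2\int_0^{p_s}\psi\le2\sep-\frac{n^2}{8s},
\]
by Claim~\ref{clm:area}. Adding the two counts proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We may assume that $J\ge j_0$. Start from one position and apply Lemma~\ref{lem:double} $J$ times. Let $\rho_j$ be the value of $\sep/n^2$ when $n=2^j$. The lemma gives $\rho_{j+1}\le\rho_j-1/(32k_j)$. Since $2^{j_0}>k_{j_0}\ge1/\eps$, inequality~\eqref{eq:sep} gives $\rho_{j_0}\le\frac12+\frac\eps2$. It also gives $\rho_J\ge\frac12-2\eps$. Hence $\sum_{j=j_0}^{J-1}1/k_j\le80\eps$, and the last term $1/k_J$ is at most $\eps$.
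\end{proof}

\section{A Fully Mergeable Randomized Summary}\label{sec:random}

The streaming summary of~\cite{KLL16} passes the input through a sampler, then through compactors of growing size, and finally into a GK summary. We follow this design and use Corollary~\ref{cor:merge}(a) for the last part. To support merges, we also run it at every larger weight scale that a later merge may need.

Let $\delta\le1/8$ and $B=\ceil{\ln(4/\delta)}$, and let $\ell$ be the least power of two with $\ell\ge5/\eps$. To \emph{fuse} two elements is to keep one of them, chosen with probability proportional to its weight, and give it the sum of the two weights. A \emph{scale} is a number $\omega=B^z$ with $z\in\mathbb Z$. The \emph{pipeline} at scale $\omega$ summarizes the whole input. It places each element it holds, including the result of a fusion, according to its weight:
\begin{itemize}
\item An element of weight less than $\omega/\ell$ goes to a \emph{reservoir}, which holds at most one element.
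\item An element of weight in $[2^{-i}\omega,2^{1-i}\omega)$, where $1\le i\le\log\ell$, goes to \emph{buffer} $i$. This buffer holds fewer than $c_i=2\ceil{2^{-i/2}\ell}$ elements.
\item An element of weight at least $\omega$ is merged into a summary from Corollary~\ref{cor:merge}(a), with accuracy $1/\ell$ and $N=\ell B^2$.
\end{itemize}

\begin{algo}\label{alg:random}
The randomized summary. An input of weight $W$ is represented by its pipelines at all scales $\omega\ge W/(\ell B^2)$. To merge two summaries, do the following at each scale required by the union.
\begin{enumerate}
\item[(i)] Merge the deterministic summaries, unite corresponding buffers, and fuse the reservoir elements if there are two.
\item[(ii)] While some buffer $i$ holds at least $c_i$ elements, \emph{compact} it: remove $c_i$ of them, sort them, and fuse the first with the second, the third with the fourth, and so on.
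\end{enumerate}
A query uses the contents of the pipeline with $W/(\ell B^2)\le\omega<W/(\ell B)$ as $\hat S$.
\end{algo}

Total weight only grows, so both summaries have every pipeline that their union requires. Each deterministic summary receives at most $W/\omega\le N$ elements. A pipeline with $\omega>\ell W$ is just one reservoir element, sampled from the whole input in proportion to weight. All such pipelines share a single sample, which does not affect the distribution of any one of them.

\begin{theorem}\label{thm:random}
Algorithm~\ref{alg:random} uses $O(\frac1\eps\log\log\frac1\delta)$ space. For any fixed input with positive weights, any fixed merge tree, and any fixed $\phi$, its answer satisfies Definition~\ref{def:summary} with probability at least $1-\delta$.
\end{theorem}
\begin{proof}
\emph{Space.} There are $O(\log\ell)$ scales with $\omega\le\ell W$. Their reservoirs and bookkeeping take $O(\log^2\ell)=O(\ell)$ space. The two smallest scales use $O(\ell\log B)$ space each. Number the other scales $m=0,1,\dots$, so that scale $m$ has $\omega\ge2^mW/\ell$. Its deterministic summary holds at most $2^{-m}\ell$ elements. Since $c_i\le4\cdot2^{-i/2}\ell$, its buffer $i$ holds at most
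\[
\min\{c_i,\,2^{i-m}\ell\}\le c_i^{3/4}(2^{i-m}\ell)^{1/4}\le4\ell\,2^{-i/8-m/4}
\]
elements. These bounds sum to $O(\ell)$ over all $i$ and $m$.

\emph{Error.} Fix a prefix $I$ and consider the pipeline used by the query. Let $X$ be the total change that fusions cause in the weight of $I$. We write $X$ as a sum of steps, each of conditional mean zero and confined to an interval whose length is known before the step.

The maximal groups of input elements fused in reservoirs depend only on the weights and the merge tree. A group has weight $M<2\omega/\ell$ and is replaced by one member, chosen in proportion to weight and independently of the other groups. We take these choices as the first steps. Each has interval length $M$, so their squared lengths sum to at most $2\omega W/\ell$.

The remaining steps are the compactions. In a compaction of buffer $i$, at most one fused pair is split by $I$, so the length is at most $2^{2-i}\omega$. The compaction moves weight at least $c_i2^{-i}\omega$ out of the buffer, and this weight never returns. So the squared lengths for buffer $i$ sum to at most
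\[
\frac{2^iW}{c_i\omega}\,(2^{2-i}\omega)^2\le8\cdot2^{-i/2}\,\frac{\omega W}\ell .
\]
On every outcome, all squared lengths together are thus at most $V:=22W^2/(\ell^2B)$.

By Hoeffding's lemma, for every real $\theta$ the process $\exp(\theta X_t-\theta^2V_t/8)$ is a supermartingale, where $X_t$ and $V_t$ are the sums of the first $t$ steps and of their squared lengths. It follows that
\[
\Pr\big[|X|>4W/\ell\big]\le2\exp\big(-2(4W/\ell)^2/V\big)\le2e^{-B}\le\delta/2 .
\]
The deterministic summary adds an error of at most $W/\ell$, whichever elements it receives. So $|S(I)-\hat S(I)|\le5W/\ell\le\eps W$ with probability at least $1-\delta/2$. A union bound over the two prefixes of Claim~\ref{clm:query} completes the proof.
\end{proof}

\end{document}
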